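# Solitary Rossby waves as end states of atmospheric flow in a zonal band

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small-amplitude solitary Rossby waves on a sheared zonal current are nonlinearly asymptotically stable for the inviscid $\beta$-plane equation in an infinitely long band. Every solution with bounded vorticity that starts $L^2$-close to such a wave converges to a nearby solitary wave, in a region that contains the wave and all the fluid ahead of it. The perturbation needs no smoothness, decay, sign or symmetry, and no assumption is made on the solution at later times. For the Couette flow, the result applies as soon as $\beta$ exceeds the critical value at which nearby traveling waves first appear.

## 1. Introduction

The atmospheres of Jupiter and Saturn are organized at cloud level into zonal bands, within which the leading-order dynamics is described by the inviscid $\beta$-plane equation. Isolated features that drift along a band without changing shape have long been interpreted as solitary Rossby waves [5, 15, 18, 23]. This interpretation rests on a reduction to the Korteweg–de Vries (KdV) equation, an approximation meant for a finite time interval. It does not show that the waves persist under the full dynamics, or that they attract other flows.

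We consider a smooth shear flow $(u_0(y),0)$ in the band $D=\mathbb R\times(-d,d)$ with impermeable walls, and write the velocity as
$$\vec u=(u,v)=(u_0-\varphi_y,\varphi_x).$$
The perturbation vorticity $\zeta$ satisfies
$$\zeta_t+u_0\zeta_x+(\beta-u_0'')\varphi_x+\{\varphi,\zeta\}=0,\qquad \Delta\varphi=\zeta,\qquad \varphi|_{y=\pm d}=0,\tag{1.1}$$
where $\{f,g\}=f_xg_y-f_yg_x$.

Constantin, Lin and Zhu [7] classified the periodic traveling waves of the $\beta$-plane equation by their speeds. One class has no counterpart for $\beta=0$: the waves that move westward relative to every fluid particle. Near a monotone shear flow with $\beta>u_0''$, they found that such waves exist precisely when $\beta$ exceeds a value $\beta_{\rm crit}$ and the period is long enough; see also [14, 24]. They motivated this study by the possibility that traveling waves are end states of nearby evolutions, a question that existence and rigidity theorems leave open.

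Our aim is to prove that the solitary waves of this class are end states. We make three assumptions.

**(H1)** $\beta-u_0''>0$ on $[-d,d]$.

**(H2)** For some $c_*<\min u_0$, the lowest Dirichlet eigenvalue of the Rayleigh–Kuo operator
$$L=-\partial_y^2-b,\qquad b=\frac{\beta-u_0''}{V},\qquad V=u_0-c_*,$$
is zero.

Thus $c_*$ is the speed of the fastest long linear Rossby wave. Let $\chi>0$ be the eigenfunction with $\int\chi^2dy=1$, and put
$$h=\frac{\chi}{V},\qquad \kappa=\int_{-d}^d b\chi h\,dy>0,\qquad \nu=\int_{-d}^d b'\chi^2h\,dy .$$

**(H3)** $\nu\ne0$.

We set
$$c_\varepsilon=c_*-\frac{\varepsilon^2}{\kappa},\qquad R(X)=-\frac3\nu\operatorname{sech}^2\frac X2,$$
and denote the norm of $L^2(D)$ by $\|\cdot\|$.

**Theorem 1.1.** *Assume* (H1)–(H3). *There are $\varepsilon_0,a>0$ and a family of smooth, exponentially decaying solitary waves $\varphi^\varepsilon(x-c_\varepsilon t,y)$ of* (1.1), *$0<\varepsilon\le2\varepsilon_0$, with*
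$$\varphi^\varepsilon=\varepsilon^2R(\varepsilon x)\chi(y)+O(\varepsilon^4),$$
*that has the following property. Write $\zeta^\varepsilon=\Delta\varphi^\varepsilon$ and $\zeta^{\varepsilon,z}(x,y)=\zeta^\varepsilon(x-z,y)$.*

*Given $\varepsilon\le\varepsilon_0$, $M>0$ and $\sigma\in(c_\varepsilon,c_*)$, there are $\delta_0,C,\lambda>0$ such that the solution of* (1.1) *with any initial datum obeying*
$$\|\zeta_{\rm in}\|_{L^\infty}\le M,\qquad \delta:=\|\zeta_{\rm in}-\zeta^\varepsilon\|\le\delta_0$$
*satisfies the following.*

(i) *$\displaystyle\sup_{t\in\mathbb R}\inf_{z\in\mathbb R}\|\zeta(t)-\zeta^{\varepsilon,z}\|\le C\delta$.*

(ii) *There are $\varepsilon_+$ with $|\varepsilon_+-\varepsilon|\le C\delta$ and a function $x_+(t)$ with $x_+(t)/t\to c_{\varepsilon_+}$ such that*
$$\lim_{t\to\infty}\|\zeta(t)-\zeta^{\varepsilon_+,x_+(t)}\|_{L^2(D\cap\{x<\sigma t\})}=0 .$$

(iii) *If also $\|e^{-a\varepsilon x}(\zeta_{\rm in}-\zeta^\varepsilon)\|\le\delta_0$, then one can take $x_+(t)=c_{\varepsilon_+}t+x_\infty$, and*
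$$\|e^{-a\varepsilon(x-x_+(t))}(\zeta(t)-\zeta^{\varepsilon_+,x_+(t)})\|\le Ce^{-\lambda t},\qquad t\ge0 .$$

**Remark 1.2.** The constant $M$ is arbitrary, so the perturbation may contain small patches of vorticity far stronger than the wave or the shear.

Convergence in all of $L^2(D)$ is impossible unless $\zeta_{\rm in}$ is itself a solitary wave. This follows from (i), applied backward in time. The excess is shed into a wake, which (ii) places at speeds at least $\sigma$.

The theorem concerns small waves in a nonperiodic band, and $\delta_0$ depends on $\varepsilon$. It does not describe the wake, and it does not cover profiles that are even in $y$, for which $\nu=0$.

To our knowledge, Theorem 1.1 is the first nonlinear asymptotic stability theorem for a traveling wave of a two-dimensional ideal fluid that is neither a shear flow nor radially symmetric. The closest results are of three kinds.

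- Shear flows are known to be asymptotically stable through inviscid damping in Gevrey classes [4, 11, 12, 17, 24]. Guo and Luo [10] proved local convergence to shear flows for bounded vorticity in the infinite channel with $\beta=0$, using the escape of vorticity downstream.
- For vortex dipoles, the nonlinear stability that is known is orbital [1, 2, 6].
- For solitary water waves, asymptotic stability was proved in [21] at the linear level. For the Euler–Poisson system, the result of [3] is conditional on control of the solution for all time.

The proof follows the scheme of Martel and Merle [16]: a monotonicity formula produces a localized limit solution, and a rigidity theorem identifies it as a solitary wave. Rigidity is deduced from the decay estimate of Pego and Weinstein [22] for the linearized KdV equation. The idea of transferring that estimate to another model through a long-wave limit appears in [9, 21].

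Two features of (1.1) obstruct this scheme. First, the equation has no smoothing, and the vorticity perturbation need not stay small in $L^\infty$, so the conserved quantities cannot be expanded with a small remainder. We use convex duality, as in [26], to move every cubic error onto the stream function. Second, the nonlinearity loses a derivative, so the KdV semigroup cannot be used in a Duhamel formula. Instead we write the zonal flux of pseudomomentum as a sum of squares. This damps everything except one long-wave amplitude, and the amplitude is compact enough to pass to the KdV limit.

Section 2 collects the conservation laws. Section 3 constructs the waves and proves their orbital stability. Section 4 contains the monotonicity formula and Section 5 the rigidity theorem. Theorem 1.1 is proved in Section 6 and applied to monotone shear flows in Section 7.

## 2. The governing equations

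Let $\Gamma_0=\beta y-u_0'$. Equation (1.1) says that the total vorticity $\Gamma=\Gamma_0+\zeta$ is transported by $\vec u$. Yudovich's theory [27] gives, for each $\zeta_{\rm in}\in L^2\cap L^\infty$, a unique global weak solution $\zeta\in C(\mathbb R;L^2)$ with bounded vorticity. For the infinite channel see [10, Section 2]; the Coriolis force only changes the coefficient $\Gamma_0'$. We always mean this solution. It satisfies
$$\|\zeta(t)\|_{L^\infty}\le\|\zeta_{\rm in}\|_{L^\infty}+2\|\Gamma_0\|_{L^\infty},$$
and it is renormalized [8], which justifies the chain rules below.

If $\Delta\psi=r$ with $\psi|_{y=\pm d}=0$, then
$$\|\psi\|_{H^2}\le C\|r\|,\qquad \|\psi\|_{W^{1,\infty}}\le C\|\psi\|_{W^{2,4}}\le C\|r\|^{1/2}\|r\|_{L^\infty}^{1/2}.\tag{2.1}$$
For a weight $w=w(x)$, integration by parts gives
$$\int wr\psi_x=-\frac12\int w'(\psi_x^2-\psi_y^2),\qquad \int wr\psi=-\int w|\nabla\psi|^2+\frac12\int w''\psi^2 .\tag{2.2}$$
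If $w>0$ and $|w'|/w$ is small, Poincaré's inequality yields
$$\int w(\psi^2+|\nabla\psi|^2)\le C\int wr^2 .\tag{2.3}$$
We always decompose $\psi=A(x)\chi(y)+\psi^\perp$, where $A=\int\psi\chi\,dy$. By (H2) there is $\mu>0$ such that, for each $x$,
$$\int(\psi_y^2-b\psi^2)\,dy\ge\mu\int|\psi^\perp_y|^2dy .\tag{2.4}$$

Extend $\Gamma_0$ to a smooth increasing diffeomorphism of $\mathbb R$ that is affine near $\pm\infty$. Independently, extend $u_0$ smoothly so that it is constant near $\pm\infty$ and $\inf u_0>c_*$. For $c\le c_*$ let $\mathcal U_c'=u_0-c$, and put $Y(y,s)=\Gamma_0^{-1}(\Gamma_0(y)+s)$. The densities of pseudomomentum and pseudoenergy [19] are built from
$$p(y,\zeta)=\int_0^\zeta(Y(y,s)-y)\,ds,\qquad B_c(y,\zeta)=\int_0^\zeta\big(\mathcal U_c(Y(y,s))-\mathcal U_c(y)\big)\,ds .$$
The second derivatives
$$p_{\zeta\zeta}=\frac1{\Gamma_0'(Y)},\qquad (B_c)_{\zeta\zeta}=\frac{u_0(Y)-c}{\Gamma_0'(Y)}$$
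are Lipschitz in $\zeta$ and lie between positive constants. In particular $p$ is comparable to $\zeta^2$.

At fixed $\Gamma$ we have $\partial_yp=-\zeta$ and $\partial_yB_c=-(u_0-c)\zeta$. Hence
$$p_t+\operatorname{div}(p\vec u)+v\zeta=0 .\tag{2.5}$$
Since $\int v\zeta=0$ and $\frac{d}{dt}\frac12\|\nabla\varphi\|^2=-\int u_0v\zeta$, the functionals
$$P(\zeta)=\int p,\qquad H_c(\zeta)=\int B_c-\frac12\|\nabla\varphi\|^2$$
are conserved.

We shall also use the following fact. Suppose $F(0)=F'(0)=0$, and $F''$ is Lipschitz and lies between positive constants. Taylor expansion of the Legendre transform of $F$ gives
$$F(s)+s\psi\ge-\frac{\psi^2}{2F''(0)}-C|\psi|^3\qquad\text{for all }s,\psi\in\mathbb R.\tag{2.6}$$

The profile $R$ solves $-R''+R+\frac\nu2R^2=0$. Put
$$\mathcal L=-\partial_X^2+1+\nu R=-\partial_X^2+1-3\operatorname{sech}^2(X/2),\qquad S=2R+XR' .$$
The kernel of $\mathcal L$ is spanned by $R'$. We quote two results.

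**(K1)** (Weinstein [25].) There are $\mu,K>0$ such that, for $A\in H^1(\mathbb R)$,
$$\langle\mathcal LA,A\rangle\ge\mu\|A\|_{H^1}^2-K\big(\langle A,R\rangle^2+\langle A,R'\rangle^2\big).$$

**(K2)** (Pego–Weinstein [22]; see [20, Propositions 2.1–2.2], with the space variable reversed.) Let $0<a<1$ and $L^2_a=L^2(e^{-2aX}dX)$. There are a bounded projection $\mathcal P$ of $L_a^2$ onto $\operatorname{span}\{S,R'\}$ and $C,\lambda_0>0$ such that
$$\|e^{-\tau\partial_X\mathcal L}(1-\mathcal P)A\|_{L^2_a}\le Ce^{-\lambda_0\tau}\|A\|_{L^2_a},\qquad\tau\ge0 .$$

## 3. Solitary waves and their orbital stability

### 3.1. Construction of the waves

The existence of small waves is of classical type (cf. [9, 13]). We include a proof because we need the dependence on $\varepsilon$. Let $\mathcal X$ be the space of functions $\Phi(X,y)$, even in $X$, with
$$\cosh(X/2)\,\Phi\in H^2\big(\mathbb R;H^2\cap H^1_0(-d,d)\big).$$

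**Proposition 3.1.** *For small $\varepsilon>0$ there is a solitary wave of speed $c=c_\varepsilon$, depending in a $C^1$ way on $\varepsilon$, such that*
$$(\varphi^\varepsilon,\zeta^\varepsilon,\eta^\varepsilon)(x,y)=\varepsilon^2(\Phi_\varepsilon,Z_\varepsilon,\Theta_\varepsilon)(\varepsilon x,y),\qquad \eta^\varepsilon:=Y(y,\zeta^\varepsilon)-y,$$
*where, in $\mathcal X$,*
$$(\Phi_\varepsilon,Z_\varepsilon,\Theta_\varepsilon)=(R\chi,-bR\chi,-Rh)+O(\varepsilon^2),\qquad \varepsilon\partial_\varepsilon Z_\varepsilon=O(\varepsilon^2).\tag{3.1}$$
*Moreover $(B_c)_\zeta(y,\zeta^\varepsilon)=-\varphi^\varepsilon$, and, uniformly in $D$,*
$$g:=\frac1{(B_c)_{\zeta\zeta}(y,\zeta^\varepsilon)}=b+\varepsilon^2n(\varepsilon x,y)+O(\varepsilon^4),\qquad n=-\frac{b/\kappa+b'R\chi}{V}.\tag{3.2}$$

*Proof.* Define $\eta(y,\varphi)$ by $\mathcal U_c(y+\eta)=\mathcal U_c(y)-\varphi$, and let $f_c(y,\varphi)=\Gamma_0(y)-\Gamma_0(y+\eta)$. Suppose that $-\Delta\varphi=f_c(y,\varphi)$. Then the total vorticity $\Gamma_0(y+\eta)$ is a function of $\varphi-\mathcal U_c(y)=-\mathcal U_c(y+\eta)$, the stream function in the moving frame. So $\varphi$ is a traveling wave. It satisfies $(B_c)_\zeta=-\varphi$ and $g=\partial_\varphi f_c$.

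With $b_c=\Gamma_0'/(u_0-c)$, Taylor expansion gives
$$\eta=-\frac{\varphi}{u_0-c}+O(\varphi^2),\qquad f_c=b_c\varphi-\frac{b_c'}{2(u_0-c)}\varphi^2+O(\varphi^3).$$
Put $s=\varepsilon^2$ and $\varphi=s\Phi(\varepsilon x,y)$. The function $N_s(y,\Phi)=s^{-2}\big(f_c(y,s\Phi)-sb\Phi\big)$ is smooth up to $s=0$, and
$$N_0=-\frac{b}{\kappa V}\Phi-\frac{b'}{2V}\Phi^2 .$$
Since $H^2(-d,d)$ is an algebra and $N_s(y,0)=0$, it acts smoothly on $\mathcal X$. The equation becomes
$$\Phi=K_s\big(\Phi+N_s(\Phi)\big),\qquad K_s=s\big(L+s(1-\partial_X^2)\big)^{-1}.$$

Let $\Pi$ be the orthogonal projection onto $\chi$, and let $K_0=(1-\partial_X^2)^{-1}\Pi$. After conjugation by $e^{\pm X/2}$, the symbol of $1-\partial_X^2$ has real part at least $3/4$. Also, $L$ is strictly positive on $\chi^\perp$. Hence $K_s-K_0$ and $s\partial_sK_s$ are $O(s)$ as operators on $\mathcal X$.

At $s=0$ the equation is solved by $R\chi$. The linearization there is triangular. It is the identity on $\chi^\perp$, and it is $(1-\partial_X^2)^{-1}\mathcal L$ on the coefficient of $\chi$, because
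$$\int n\chi^2\,dy=-1-\nu R .\tag{3.3}$$
The latter operator is a compact perturbation of the identity and is injective on even functions.

The implicit function theorem gives $\Phi_\varepsilon=R\chi+O(s)$, and differentiating the equation gives $s\partial_s\Phi_\varepsilon=O(s)$. The other expansions follow by composition. $\square$

Elliptic regularity shows that $\|\zeta^\varepsilon\|_{H^m}=O(\varepsilon^{3/2})$ for every $m$. From (3.1),
$$|\varphi^\varepsilon|+|\varphi^\varepsilon_y|+|\zeta^\varepsilon|+|\zeta^\varepsilon_y|+\varepsilon^{-1}\big(|\varphi^\varepsilon_x|+|\zeta^\varepsilon_x|\big)\le C\varepsilon^2e^{-\varepsilon|x|/2},\tag{3.4}$$
and
$$\varepsilon\partial_\varepsilon\zeta^\varepsilon=\varepsilon^2\big(-b\chi S+O(\varepsilon^2)\big),\qquad \partial_x\zeta^\varepsilon=\varepsilon^3\big(-b\chi R'+O(\varepsilon^2)\big),\tag{3.5}$$
with errors in $L^2(e^{|X|/2}dXdy)$, $X=\varepsilon x$. Therefore
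$$\varepsilon\frac{d}{d\varepsilon}P(\zeta^\varepsilon)=\int\eta^\varepsilon\,\varepsilon\partial_\varepsilon\zeta^\varepsilon=\varepsilon^3\Big(\frac{3\kappa}2\int R^2dX+O(\varepsilon^2)\Big)>0 .\tag{3.6}$$
In particular $(\varepsilon,z)\mapsto\zeta^{\varepsilon,z}$ is injective.

### 3.2. Orbital stability

**Proposition 3.2.** *For each small $\varepsilon$ there are $\delta_0,C>0$ with the following property. If $\zeta_{\rm in}\in L^2\cap L^\infty$ and $\delta=\|\zeta_{\rm in}-\zeta^\varepsilon\|\le\delta_0$, then there is $\xi\in C^1(\mathbb R)$ such that*
$$|\xi(0)|+\|\zeta(t)-\zeta^{\varepsilon,\xi(t)}\|+|\xi'(t)-c_\varepsilon|\le C\delta,\qquad t\in\mathbb R .$$

*Proof.* **Step 1. Coercivity.** We claim that there are $\mu_\varepsilon,K_\varepsilon>0$ such that
$$\int(|\nabla\psi|^2-g\psi^2)\ge\mu_\varepsilon\|\psi\|_{H^1}^2-K_\varepsilon\Big(\int\eta^\varepsilon\Delta\psi\Big)^2\tag{3.7}$$
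for all $\psi\in H^2\cap H_0^1(D)$ with $\int\psi\varphi^\varepsilon_x=0$.

In this step the norms on the right-hand sides are taken in $dX\,dy$ or $dX$. By (2.4), (3.2), (3.3) and Young's inequality,
$$\varepsilon\int(|\nabla\psi|^2-g\psi^2)\,dxdy\ge\frac\mu2\|\psi_y^\perp\|^2+\varepsilon^2\|\psi_X^\perp\|^2+\varepsilon^2\langle\mathcal LA,A\rangle-C\varepsilon^4\|A\|^2 .$$
The orthogonality condition gives $\langle A,R'\rangle=O(\varepsilon^2\|\psi\|)$. Since $\int h''\chi\,dy=-\kappa$, (3.1) gives
$$\varepsilon^{-1}\int\eta^\varepsilon\Delta\psi\,dxdy=\varepsilon^{-1}\int\psi\,\Delta\eta^\varepsilon\,dxdy=\kappa\langle A,R\rangle+O\big(\|\psi^\perp\|+\varepsilon^2\|A\|\big).$$
Now (3.7) follows from (K1) for small $\varepsilon$.

**Step 2. Modulation.** While $\zeta(t)$ is close to the translates of $\zeta^\varepsilon$, the implicit function theorem gives $\xi(t)$ such that
$$r=\zeta(t,\cdot+\xi)-\zeta^\varepsilon,\qquad \psi=\Delta^{-1}r$$
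satisfy $\int\psi\varphi_x^\varepsilon=0$. It also gives $|\xi(0)|+\|r(0)\|\le C\delta$.

Let $G=(\Delta^{-1}\varphi^\varepsilon_x)(\cdot-\xi)$. Differentiating the condition $\int\zeta G=0$ gives
$$\xi'\int\zeta G_x=\int\big(u_0\zeta G_x+\Gamma_0'\varphi G_x+\zeta\{\varphi,G\}\big).$$
Both integrals are locally Lipschitz functions of $\zeta\in L^2$. At the wave, the first equals $-\|\varphi^\varepsilon_x\|^2$ and their ratio is $c_\varepsilon$. Thus $|\xi'-c_\varepsilon|\le C\|r\|$.

**Step 3. The Lyapunov argument.** Let $c=c_\varepsilon$ and
$$F(r)=B_c(y,\zeta^\varepsilon+r)-B_c(y,\zeta^\varepsilon)-(B_c)_\zeta(y,\zeta^\varepsilon)\,r .$$
Since $(B_c)_\zeta(y,\zeta^\varepsilon)=-\varphi^\varepsilon$, the conserved difference is
$$\mathcal H:=H_c(\zeta)-H_c(\zeta^\varepsilon)=\int F(r)-\frac12\|\nabla\psi\|^2 .$$
Evaluating at $t=0$ gives $\mathcal H\le C\delta^2$. By (2.6) and $\int r\psi=-\|\nabla\psi\|^2$,
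$$\mathcal H\ge\frac12\int(|\nabla\psi|^2-g\psi^2)-C\|\psi\|_{H^1}^3 .$$
Conservation of $P$ gives $\int\eta^\varepsilon r=O(\delta+\|r\|^2)$. Hence (3.7) yields $\|\psi\|_{H^1}^2\le C(\delta^2+\|r\|^3)$.

Since $F(r)$ is comparable to $r^2$, it follows that $\|r\|^2\le C(\delta^2+\|r\|^3)$. A continuity argument completes the proof. $\square$

## 4. Zonal transport of pseudomomentum

We say that a solution has property $(\mathrm O_\delta)$ on a time interval if, for some Lipschitz function $\xi$,
$$\|\zeta(t)\|_{L^\infty}\le M,\qquad \|\zeta(t)-\zeta^{\varepsilon,\xi(t)}\|\le\delta,\qquad |\xi'(t)-c_\varepsilon|\le\delta .$$
Unless stated otherwise, constants may now depend on $\varepsilon$, $M$ and $\sigma$, but not on $\delta$ or on time.

**Lemma 4.1.** *Let $c_\varepsilon<\sigma<c_*$. There are $k\in(0,\varepsilon/2]$ and $C$ such that the following holds for small $\delta$. If $\zeta$ has property $(\mathrm O_\delta)$, $\ell(t)=\ell_0+\sigma t$ and $W(x)=(1+e^{kx})^{-1}$, then*
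$$I(t)=\int W(x-\ell(t))\,p(y,\zeta(t))\quad\text{satisfies}\quad I'(t)\le Ce^{-k|\ell(t)-\xi(t)|}.$$
*For $\sigma=(c_\varepsilon+c_*)/2$ one can take $k=k_0\varepsilon$, with $k_0\in(0,1/2]$ independent of $\varepsilon$ and $M$.*

*Proof.* Put $w=-W'(x-\ell)>0$. Then $|w'|\le kw$, $|w''|\le k^2w$ and $w\le ke^{-k|x-\ell|}$. By (2.5) and (2.2),
$$I'=-\int w\Big[(V+c_*-\sigma-\varphi_y)\,p+\frac12(\varphi_x^2-\varphi_y^2)\Big].$$
By (2.6) applied to $F=Vp$, we have $Vp\ge-\zeta\varphi-\frac12b\varphi^2-C|\varphi|^3$. Using (2.2)–(2.4), we obtain
$$\begin{aligned}\int w\Big[Vp+\frac12(\varphi_x^2-\varphi_y^2)\Big]&\ge\frac12\int w\big(\varphi_y^2-b\varphi^2+3\varphi_x^2\big)-\frac12\int w''\varphi^2-C\int w|\varphi|^3\\&\ge-C_0k^2\int wp-C\int w|\varphi|^3,\end{aligned}$$
where $C_0$ depends only on $u_0$, $\beta$ and $d$. Choose $k$ with $C_0k^2\le(c_*-\sigma)/2$. Then
$$I'\le-\frac{c_*-\sigma}2\int wp+C\int w\big(|\varphi|+|\varphi_y|\big)(p+\varphi^2).$$

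By (2.1) and (3.4), $|\varphi|+|\varphi_y|\le C\delta^{1/2}+Ce^{-\varepsilon|x-\xi|/2}$. The contribution of $C\delta^{1/2}$ is absorbed by the negative term, using (2.3). For the other contribution, $we^{-\varepsilon|x-\xi|/2}\le ke^{-k|\ell-\xi|}$, and $\int(p+\varphi^2)$ is bounded. $\square$

For small $\delta$, the line $\ell$ moves east relative to $\xi$ at a speed at least $\theta=(\sigma-c_\varepsilon)/2$. Let $t_0\le t_1$ and $\rho\ge0$. We integrate the inequality for two choices of the line.

If $\ell(t_1)=\xi(t_1)-\rho$, we get
$$\int_{x<\xi(t_1)-\rho}\zeta(t_1)^2\le Ce^{-k\rho}+C\int W\big(x-\xi(t_0)+\theta(t_1-t_0)\big)\,\zeta(t_0)^2 .\tag{4.1}$$
If $\ell(t_0)=\xi(t_0)+\rho$, we get
$$I(t_1)\le I(t_0)+Ce^{-k\rho}.\tag{4.2}$$

## 5. Rigidity near the solitary waves

We write $|f|_\alpha=\|e^{-\alpha x}f\|$. In Subsections 5.1 and 5.2 the constants are independent of $\varepsilon$ and $M$, and we use the variables
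$$X=\varepsilon x,\qquad \tau=\varepsilon^3t/\kappa,\qquad\text{with the norm}\qquad \|f\|_*^2=\varepsilon|f|_\alpha^2=\int e^{-2\alpha X/\varepsilon}f^2\,dXdy .$$

### 5.1. A weighted energy estimate

For a solution $\zeta$, let $r(t)=\zeta(t,\cdot+c_\varepsilon t)-\zeta^\varepsilon$ and $\psi=\Delta^{-1}r=A\chi+\psi^\perp$. Then
$$r_t+(V+\varepsilon^2/\kappa)\,r_x+\Gamma_0'\psi_x+\{\varphi^\varepsilon,r\}+\{\psi,\zeta^\varepsilon\}+\{\psi,r\}=0 .\tag{5.1}$$

**Lemma 5.1.** *There are $a\in(0,k_0/4]$ and $\mu,C>0$ such that the following holds for small $\varepsilon$ and $a\varepsilon/2\le\alpha\le2a\varepsilon$. If $|r(0)|_\alpha<\infty$, then $E=\frac12\|r/\sqrt{\Gamma_0'}\|_*^2$ satisfies*
$$\frac{dE}{d\tau}+\mu\Big(E+\|\psi_X\|_*^2+\frac{\|r+b\psi\|_*^2+\|\psi^\perp_y\|_*^2}{\varepsilon^2}\Big)\le C\int e^{-2\alpha X/\varepsilon-|X|/2}A^2\,dX\tag{5.2}$$
*as long as $\|\nabla\psi\|_{L^\infty}\le\varepsilon^{7/2}$. In particular $dE/d\tau\le CE$.*

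*Proof.* Let $w=e^{-2\alpha x}$. We multiply (5.1) by $wr/\Gamma_0'$. That $E$ stays finite follows by doing this first with the bounded weights $(e^{2\alpha x}+1/j)^{-1}$ and using (2.3) and Grönwall's inequality. By (2.2),
$$\frac{d}{dt}\int\frac{wr^2}{2\Gamma_0'}+\alpha\mathcal F=\mathcal E,$$
where
$$\mathcal F=\int w\Big[\frac{r^2}b+\frac{\varepsilon^2r^2}{\kappa\Gamma_0'}+\psi_x^2-\psi_y^2\Big],\qquad \mathcal E=\frac12\int r^2\Big\{\varphi^\varepsilon+\psi,\frac w{\Gamma_0'}\Big\}-\int\frac{wr}{\Gamma_0'}\{\psi,\zeta^\varepsilon\}.$$

The second identity in (2.2) turns the flux into
$$\mathcal F=\int w\Big[\frac{(r+b\psi)^2}{b}+(\psi_y^2-b\psi^2)+3\psi_x^2+\frac{\varepsilon^2r^2}{\kappa\Gamma_0'}-4\alpha^2\psi^2\Big].$$
Fix $a$ so small that (2.3) absorbs the last term into half of the preceding one. By (2.4),
$$\mathcal F\ge\mu\int w\big[(r+b\psi)^2+|\psi_y^\perp|^2+\psi_x^2+\varepsilon^2r^2\big].$$

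By (3.4),
$$\begin{aligned}|\mathcal E|&\le C\int we^{-\varepsilon|x|/2}\big(\varepsilon^3r^2+\varepsilon^2|r||\psi_x|+\varepsilon^3|r||\psi_y|\big)+C\varepsilon^{7/2}\int wr^2\\&\le\frac{\alpha}4\mathcal F+C\varepsilon^3\int we^{-\varepsilon|x|/2}(r^2+\psi_y^2).\end{aligned}$$
For each $x$,
$$\int(r^2+\psi_y^2)\,dy\le CA^2+C\int\big((r+b\psi)^2+|\psi_y^\perp|^2\big)\,dy .$$
The last integral contributes $O(\varepsilon^3\mathcal F)$, which is absorbed because $\alpha\ge a\varepsilon/2$. Rescaling gives (5.2). $\square$

### 5.2. Contraction over one long-wave time interval

**Proposition 5.2.** *There are $T,\varepsilon_1>0$ such that the following holds. Let $\varepsilon\le\varepsilon_1$, $|\alpha-a\varepsilon|\le\varepsilon^2$ and $t_*=\kappa T/\varepsilon^3$. Suppose that*
$$\rho:=|r(0)|_\alpha\le\varepsilon^{10},\qquad \|\nabla\psi(t)\|_{L^\infty}\le\varepsilon^4\quad\text{for }0\le t\le2t_* .$$
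*Then there are $\varepsilon'$ and $z$ with $|\varepsilon'-\varepsilon|+|z|\le\varepsilon^{-3}\rho$ and*
$$\big|\zeta(t_*,\cdot+z+c_{\varepsilon'}t_*)-\zeta^{\varepsilon'}\big|_\alpha\le\rho/2 .$$

*Proof.* The case $\rho=0$ is trivial. It suffices to find $T$ such that, for every sequence of such solutions with $\varepsilon\to0$, the conclusion holds along a subsequence. We suppress the index of the sequence.

**Step 1. The long-wave limit.** Consider any sequence as in Lemma 5.1 on $0\le\tau\le3T/2$, with $\varepsilon\to0$ and $\alpha/\varepsilon\to a$. Divide $r$, $\psi$ and $A$ by positive numbers $N$, denote the quotients by $\hat r$, $\hat\psi$ and $\hat A$, and put
$$m=\int\hat r h\,dy .$$
Suppose that $\|\hat r(0)\|_*\le C_1$ and that $m(0)\to-\kappa A_0$ in distributions. We claim that, for any $\tau_\varepsilon\to T$, along a subsequence,
$$\limsup\|\hat r(\tau_\varepsilon)\|_*^2\le CC_1^2e^{-\mu T}+C\int_0^Te^{-\mu(T-\tau)}\big\|e^{-\tau\partial_X\mathcal L}A_0\big\|_{L^2_a}^2\,d\tau .\tag{5.3}$$

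By (5.2), $\|\hat r\|_*$ is bounded, $\|\hat\psi_X\|_*$ is bounded in $L^2_\tau$, and $\|\hat r+b\hat\psi\|_*+\|\hat\psi^\perp_y\|_*\to0$ in $L^2_\tau$. Along a subsequence, therefore, there is $\mathcal A\in L^\infty_\tau L^2_a$ such that, locally in $X$,
$$\hat\psi\rightharpoonup\mathcal A\chi\ \text{ in }L^2_\tau H^1_{X,y},\qquad \hat r\rightharpoonup-b\mathcal A\chi\ \text{ in }L^2,\qquad m+\kappa\hat A\to0\ \text{ in }L^2 .$$

Multiply (5.1) by $h$ and integrate in $y$. We have $hV=\chi$ and $h\Gamma_0'=b\chi$. Since $L\chi=0$, we also have $\int(r+b\psi)\chi\,dy=A_{xx}$. This gives the exact equation
$$\frac{m_\tau+m_X}{\kappa}+\hat A_{XXX}+\int h\big(\{\Phi_\varepsilon,\hat r\}+\{\hat\psi,Z_\varepsilon\}\big)dy=\varepsilon^{-3}\Big(\int h'\psi_x\hat r\,dy+\varepsilon\,\partial_X\!\int h\psi_y\hat r\,dy\Big).\tag{5.4}$$
Here the brackets are taken in $(X,y)$, and
$$\int h\{\Phi,\hat r\}\,dy=-\int h'\Phi_X\hat r\,dy-\partial_X\int h\Phi_y\hat r\,dy .$$

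The right-hand side of (5.4) is $O(\varepsilon^{1/2})$ in $L^\infty_\tau H^{-1}_{\rm loc}$. Thus $m_\tau$ is bounded in $L^2_\tau H^{-2}_{\rm loc}$, and $m\to-\kappa\mathcal A$ in $C_\tau H^{-1}_{\rm loc}$ by the Arzelà–Ascoli theorem. Hence $\mathcal A(0)=A_0$. Interpolation with the bound on $\hat A$ in $L^2_\tau H^1_{\rm loc}$ shows that $\hat A\to\mathcal A$ strongly in $L^2_\tau L^2_{\rm loc}$.

By (3.1), $\Phi_\varepsilon$ and $Z_\varepsilon$ converge in $C^1$. So the bracket terms in (5.4) converge in distributions to
$$\int h\big(\{R\chi,-b\mathcal A\chi\}+\{\mathcal A\chi,-bR\chi\}\big)\,dy=-(R\mathcal A)_X\int hb'\chi^2dy=-\nu(R\mathcal A)_X .$$
Consequently $\mathcal A_\tau+\partial_X\mathcal L\mathcal A=0$.

This equation has at most one solution in $L^\infty_\tau L^2_a$ with given datum. Indeed, after conjugation by $e^{-aX}$, the symbol of $\partial_X-\partial_X^3$ at frequency $\omega$ has real part $a-a^3+3a\omega^2$. In Duhamel's formula the term $\nu(R\mathcal A)_X$ therefore produces only an integrable factor $\tau^{-1/2}$. Thus $\mathcal A=e^{-\tau\partial_X\mathcal L}A_0$.

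Because of the factor $e^{-|X|/2}$, strong local convergence is enough to pass to the limit in $L^1_\tau$ on the right-hand side of (5.2). Integrating (5.2) gives (5.3).

**Step 2. Choice of the new wave.** Return to the given sequence and take $N=\|r(0)\|_*=\varepsilon^{1/2}\rho$. Along a subsequence, $m(0)\to-\kappa A^0$ in distributions, with $\|A^0\|_{L^2_a}\le C$. Write $\mathcal PA^0=l_1S+l_2R'$, so that $|l_1|+|l_2|\le C$, and set
$$\vartheta=N/\varepsilon^2,\qquad \varepsilon'=\varepsilon(1+l_1\vartheta),\qquad z=-l_2\vartheta/\varepsilon .$$
Then $\vartheta\to0$ and $|\varepsilon'-\varepsilon|+|z|\le C\varepsilon^{-5/2}\rho$. By (3.5) and the mean value formula,
$$N^{-1}\big(\zeta^{\varepsilon',z}-\zeta^\varepsilon\big)+b\chi\,\mathcal PA^0\to0\quad\text{in }\|\cdot\|_* .\tag{5.5}$$

Consider the new difference $\tilde r(t)=\zeta(t,\cdot+z+c_{\varepsilon'}t)-\zeta^{\varepsilon'}$. For $t\le2t_*$, (3.5) gives
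$$\|\zeta^{\varepsilon',z+c_{\varepsilon'}t}-\zeta^{\varepsilon,c_\varepsilon t}\|\le C(1+T)\rho .$$
By (2.1), the velocities of these two waves differ by $O(\varepsilon^5)$. Hence $\tilde r$ satisfies the hypotheses of Lemma 5.1 with $\varepsilon'$ in place of $\varepsilon$.

Since $\varepsilon'/\varepsilon\to1$ and $\varepsilon z\to0$, (5.5) shows that Step 1 applies to $\tilde r/N$ with $A_0=(1-\mathcal P)A^0$. The constant $C_1$ is independent of $T$ and of the sequence. By (5.3) and (K2),
$$\limsup\frac{|\tilde r(t_*)|_\alpha^2}{\rho^2}\le Ce^{-\mu T}+C\int_0^Te^{-\mu(T-\tau)-2\lambda_0\tau}\,d\tau ,$$
with $C$ independent of $T$ and of the sequence. We fix $T$ so that the right-hand side is less than $1/4$. $\square$

### 5.3. Exponential convergence and rigidity

We now fix $\varepsilon_0\le\varepsilon_1/2$ so small that all the preceding statements hold for parameters up to $2\varepsilon_0$. We also require that $\|\varphi^\varepsilon_y\|_{L^\infty}\le\frac12\min V$ for these parameters. Let $\varepsilon\le\varepsilon_0$ and $\alpha=a\varepsilon$.

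**Proposition 5.3.** *Given $\varepsilon$ and $M$, there are $\delta_1,C,\lambda>0$ such that the following holds. Let $\delta\le\delta_1$, let $\zeta$ have property $(\mathrm O_\delta)$ on $[0,\infty)$, and suppose that $|\zeta(0,\cdot+\xi(0))-\zeta^\varepsilon|_\alpha\le\delta$. Then there are $\varepsilon_+$ and $x_+(t)=c_{\varepsilon_+}t+x_\infty$ such that, for $t\ge0$,*
$$|\varepsilon_+-\varepsilon|\le C\delta,\qquad |x_+(t)-\xi(t)|\le1,\qquad |\zeta(t,\cdot+x_+(t))-\zeta^{\varepsilon_+}|_\alpha\le C\delta e^{-\lambda t}.$$

*Proof.* We construct times $t_j$ and parameters $(\varepsilon^{(j)},x_j)$, starting from $t_0=0$, $\varepsilon^{(0)}=\varepsilon$ and $x_0=\xi(0)$. They will satisfy $|x_j-\xi(t_j)|\le1$ and
$$|\zeta(t_j,\cdot+x_j)-\zeta^{\varepsilon^{(j)}}|_\alpha\le2^{-j}\delta,\tag{5.6}$$
$$|\varepsilon^{(j+1)}-\varepsilon^{(j)}|+\big|x_{j+1}-x_j-c_{\varepsilon^{(j+1)}}(t_{j+1}-t_j)\big|\le C2^{-j}\delta .\tag{5.7}$$

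Suppose that step $j$ has been reached. By (5.7), $|\varepsilon^{(j)}-\varepsilon|\le C\delta$. By (5.6) and $(\mathrm O_\delta)$, the waves $\zeta^{\varepsilon^{(j)},x_j-\xi(t_j)}$ and $\zeta^\varepsilon$ are $C\delta$-close in the $L^2$ norm with weight $\min\{1,e^{-\alpha x}\}$. Injectivity and compactness of the parameter set then give $|x_j-\xi(t_j)|=o(1)$ as $\delta\to0$, uniformly in $j$.

Put $t_{j+1}=t_j+\kappa T/(\varepsilon^{(j)})^3$. By $(\mathrm O_\delta)$, for $0\le t-t_j\le2(t_{j+1}-t_j)$ the solution is $o(1)$-close in $L^2$ to the exact wave issuing from $\zeta^{\varepsilon^{(j)},x_j}$ at time $t_j$. By (2.1), the hypotheses of Proposition 5.2 hold for small $\delta$. That proposition gives (5.7), and (5.6) at step $j+1$. Also $|x_{j+1}-\xi(t_{j+1})|\le o(1)+C\delta\le1$, which closes the induction.

By (5.7), $\varepsilon^{(j)}\to\varepsilon_+$ and $x_j-c_{\varepsilon_+}t_j\to x_\infty$, with errors $O(2^{-j}\delta)$. The steps $t_{j+1}-t_j$ are bounded, and Lemma 5.1 controls the intermediate times. $\square$

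**Theorem 5.4.** *Given $\varepsilon\le\varepsilon_0$ and $M$, let $\delta$ be small enough. Suppose that $\zeta$ has property $(\mathrm O_\delta)$ on $\mathbb R$ and that*
$$\lim_{\rho\to\infty}\ \sup_{t\in\mathbb R}\int_{x<\xi(t)-\rho}\zeta(t)^2=0 .$$
*Then $\zeta(t)=\zeta^{\varepsilon',z+c_{\varepsilon'}t}$ for some $\varepsilon'$ near $\varepsilon$ and some $z$ with $|z-\xi(0)|\le1$.*

**Remark 5.5.** In particular, the only solutions near $\zeta^\varepsilon$ whose orbits are precompact in $L^2$ modulo translations are the solitary waves. There are no localized time-periodic or quasi-periodic oscillations of the wave.

*Proof of Theorem 5.4.* Use (4.1) with $k=k_0\varepsilon\ge4\alpha$, and let $t_0\to-\infty$. This gives
$$\int_{x<\xi(t)-\rho}\zeta(t)^2\le Ce^{-4\alpha\rho}\qquad\text{for all }t\in\mathbb R,\ \rho\ge0 .$$
The wave $\zeta^{\varepsilon,\xi(t)}$ obeys the same bound. Splitting the integral at $x=-\rho$, with $e^{2\alpha\rho}=1/\delta$, we obtain
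$$|\zeta(t,\cdot+\xi(t))-\zeta^\varepsilon|_\alpha^2\le e^{2\alpha\rho}\delta^2+Ce^{-2\alpha\rho}\le C\delta\qquad\text{for all }t.$$

Apply Proposition 5.3 from the initial time $-j$, with $C\delta^{1/2}$ in place of $\delta$. It shows that $\zeta(0)$ is within $Ce^{-\lambda j}$, in $|\cdot|_\alpha$, of a wave whose parameters lie in a fixed compact set. Letting $j\to\infty$, we find that $\zeta(0)$ is such a wave. The conclusion follows from uniqueness. $\square$

## 6. Asymptotic stability

*Proof of Theorem 1.1.* Part (i) is Proposition 3.2. It also gives property $(\mathrm O_{C\delta})$ on $\mathbb R$, with a larger $M$. We turn to (ii).

**Step 1. Every weak limit is a solitary wave.** By (4.1) with $t_0=0$,
$$\limsup_{t\to\infty}\int_{x<\xi(t)-\rho}\zeta(t)^2\le Ce^{-k\rho},\qquad\rho\ge0 .\tag{6.1}$$
Given $t_j\to\infty$, let
$$\zeta_j(t)=\zeta(t_j+t,\cdot+\xi(t_j)),\qquad \xi_j(t)=\xi(t_j+t)-\xi(t_j).$$
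The $\zeta_j$ are bounded in $L^2\cap L^\infty$ and uniformly Lipschitz in time with values in $H^{-1}$. Along a subsequence, $\xi_j\to\tilde\xi$ locally uniformly and $\zeta_j(t)\rightharpoonup\tilde\zeta(t)$ for every $t$. By (2.1), the velocities converge locally uniformly in space for every $t$.

Hence $\tilde\zeta$ solves (1.1) on $\mathbb R$ and has property $(\mathrm O_{C\delta})$. It inherits the bound (6.1) at every time. By Theorem 5.4,
$$\tilde\zeta(t)=\zeta^{\varepsilon',z+c_{\varepsilon'}t},\qquad|z|\le1 .$$
Since $\|\zeta^{\varepsilon',z}-\zeta^\varepsilon\|\le C\delta$, (3.6) gives $|\varepsilon'-\varepsilon|\le C\delta$.

**Step 2. No small-scale vorticity remains near the wave.** By (2.5), we may assume that $p(y,\zeta_j(t))$ converges weak-$*$ to a limit $\bar p(t)$ for every $t$. By convexity, the defect
$$\mathfrak m=\bar p-p(y,\tilde\zeta)$$
is nonnegative.

We pass to the limit in (2.5) and subtract the same identity for $\tilde\zeta$. The source terms cancel because they are linear in the vorticity. Thus $\mathfrak m$ is transported by the smooth velocity field of the limiting wave.

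In this flow every particle moves east relative to $\tilde\xi$ at a speed at least $\mu=\frac12\min V$. For any real $\rho$ and for $t\to-\infty$, (6.1) therefore gives
$$\int_{x<\rho}\mathfrak m(0)\le\int_{x<\tilde\xi(t)+\rho-\mu|t|}\mathfrak m(t)\le Ce^{-k(\mu|t|-\rho)}\to0 .$$
So $\mathfrak m(0)=0$. Since $p$ is uniformly convex in $\zeta$, it follows that $\zeta_j(0)\to\zeta^{\varepsilon',z}$ strongly in $L^2_{\rm loc}$. By (6.1),
$$\zeta(t_j,\cdot+\xi(t_j))\to\zeta^{\varepsilon',z}\quad\text{in }L^2(\{x<\rho\})\ \text{ for every }\rho .\tag{6.2}$$

**Step 3. The limiting amplitude is unique.** Fix $\sigma'\in(\sigma,c_*)$. Apply (4.2) with $t_0=t_j$ to the line
$$\ell(t)=\xi(t_j)+\rho+\sigma'(t-t_j),$$
using the value of $k$ that corresponds to $\sigma'$. By (6.2), $\limsup_jI(t_j)\le P(\zeta^{\varepsilon'})$. For fixed $j$, we have $\ell(t)-\sigma t\to\infty$. Letting $t\to\infty$, then $j\to\infty$, and then $\rho\to\infty$, we get
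$$\limsup_{t\to\infty}\int_{x<\sigma t}p(y,\zeta(t))\le P(\zeta^{\varepsilon'}).\tag{6.3}$$

For small $\delta_0$ we also have $\sigma t-\xi(t)\to\infty$. If another sequence of times has limit parameter $\varepsilon''$, then (6.2) for that sequence and (6.3) give $P(\zeta^{\varepsilon''})\le P(\zeta^{\varepsilon'})$. By symmetry and (3.6), $\varepsilon''=\varepsilon'$. We call this common value $\varepsilon_+$.

**Step 4. Conclusion.** By (6.2) and (6.3),
$$\lim_{\rho\to\infty}\ \limsup_{j\to\infty}\int_{\xi(t_j)+\rho<x<\sigma t_j}\zeta(t_j)^2=0 .$$
Thus $\|\zeta(t_j)-\zeta^{\varepsilon_+,\xi(t_j)+z}\|_{L^2(\{x<\sigma t_j\})}\to0$.

Let $x_+(t)$ minimize $\|\zeta(t)-\zeta^{\varepsilon_+,x_+}\|_{L^2(\{x<\sigma t\})}$ subject to $|x_+-\xi(t)|\le1$. Every sequence of times has a subsequence as above, so this minimum tends to zero as $t\to\infty$.

Along such a subsequence, Step 1 gives
$$x_+(t_j)-\xi(t_j)\to z,\qquad x_+(t_j+1)-\xi(t_j)\to z+c_{\varepsilon_+}.$$
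Hence $x_+(t+1)-x_+(t)\to c_{\varepsilon_+}$, and so $x_+(t)/t\to c_{\varepsilon_+}$. This proves (ii).

Under the hypothesis of (iii), Proposition 5.3 applies at $t=0$, since $|\xi(0)|\le C\delta$. Its conclusion implies local convergence to a wave. By injectivity, this wave has the amplitude $\varepsilon_+$ found in (ii), and the two position functions differ by $o(1)$. This proves (iii). $\square$

## 7. Applications to monotone shear flows

Suppose that $u_0'\ne0$ on $[-d,d]$. Let $\lambda_1(\beta,c)$ be the lowest Dirichlet eigenvalue of
$$-\partial_y^2-\frac{\beta-u_0''}{u_0-c},\qquad c\le\min u_0 .$$
We use three facts from [7, Section 5.2]:

- $\lambda_1(\cdot,\min u_0)$ is decreasing and has a unique zero $\beta_{\rm crit}$;
- $\lambda_1(\beta,c)\to\lambda_1(\beta,\min u_0)$ as $c\uparrow\min u_0$;
- $\lambda_1(\beta,c)\to\pi^2/(4d^2)$ as $c\to-\infty$.

Under (H1), $\lambda_1$ is continuous and strictly decreasing in $c$. Thus (H2) holds if and only if $\beta>\beta_{\rm crit}$.

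**Corollary 7.1.** *Let $u_0$ be a linear or parabolic profile with $u_0'\neq0$ on $[-d,d]$, and let $\beta>\max\{u_0'',\beta_{\rm crit}\}$. Then Theorem 1.1 applies. Moreover, for every $m\ge2$, every $H^m$-neighborhood of $\zeta=0$ contains a nonempty open set of data whose solutions converge to solitary waves in the sense of Theorem 1.1* (ii).

*Proof.* Conditions (H1) and (H2) hold by assumption. Since $u_0'''=0$, the function $b'=-bu_0'/V$ has a fixed sign, so (H3) holds. The last assertion follows from $\|\zeta^\varepsilon\|_{H^m}=O(\varepsilon^{3/2})$ and the embedding $H^m\subset L^2\cap L^\infty$. $\square$

**Example 7.2.** For the Couette flow $u_0(y)=y$ on $[-1,1]$, the numerical value reported in [7] is $\beta_{\rm crit}\approx1.8352$. For every $\beta>\beta_{\rm crit}$ we have $\nu<0$, so to leading order the vorticity of the wave has the same sign as that of the shear. These waves travel west faster than every fluid particle. They are the end states of open sets of arbitrarily small smooth disturbances of the Couette flow.
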